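# The Baum–Connes conjecture fails for every crossed-product functor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely generated group $G$ and a separable $G$-$C^*$-algebra $A$ for which the assembly map is not surjective for any crossed product between the maximal and the reduced one. This disproves the Baum–Guentner–Willett reformulation of the Baum–Connes conjecture, and shows that no choice of crossed-product functor or coaction functor repairs the conjecture. The main step is a weak embedding of finite Schreier graphs of a Kazhdan group into a finitely generated group.

## 1. Introduction

Let $G$ be a countable group and $A$ a separable $G$-$C^*$-algebra. Every completion $A\rtimes_\mu G$ between the maximal and reduced crossed products has an assembly map
$$\mathrm{as}_\mu\colon K_*^{\rm top}(G;A)\to K_*(A\rtimes_{\max}G)\to K_*(A\rtimes_\mu G).$$

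**Previous results.** The map $\mathrm{as}_r$ is an isomorphism for a-T-menable groups [HK] and for hyperbolic groups [La2]. Higson, Lafforgue and Skandalis [HLS] showed that it fails to be one for groups containing expanders [Gro, Os], because the reduced crossed product is not exact. The maximal crossed product is exact, but property (T) obstructs the surjectivity of $\mathrm{as}_{\max}$.

Baum, Guentner and Willett [BGW] therefore conjectured that $\mathrm{as}_{\mathcal E}$ is always an isomorphism, where $\mathcal E$ is the smallest exact and Morita compatible crossed-product functor. They showed that neither obstruction applies to $\mathcal E$. Their conjecture is the main motivation for the theories of exotic crossed products [BEW1] and coaction functors [KLQ].

In 2026 the reduced conjecture was disproved with trivial coefficients ([OAI]; see the account in [AF]). That example does not by itself decide the conjecture of [BGW], since the proof in [BEW2] that $C^*_{\mathcal E}(G)=C^*_r(G)$ has a gap (see its erratum). I know of no earlier counterexample for $\mathcal E$.

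**New results.**

**Theorem A.** *There are a finitely generated group $G$, a separable $G$-$C^*$-algebra $A$, and a projection $\mathbf p\in A\rtimes_{\max}G$ whose class in $K_0(A\rtimes_rG)$ is not in the range of $\mathrm{as}_r$. Consequently $\mathrm{as}_\mu$ is not surjective for any completion $A\rtimes_\mu G$ between the maximal and reduced ones.*

In particular the Baum–Guentner–Willett conjecture is false. So is its analogue for every crossed product arising from a coaction functor or from a large ideal of $B(G)$.

**Theorem B.** *There is an infinite hyperbolic group $\Gamma$ with property (T), linear in positive characteristic, with finite-index subgroups $H_i$ and uniformly Lipschitz maps $f_i\colon H_i\backslash\Gamma\to G$ such that*
$$\max_{g\in G}|f_i^{-1}(g)|\,/\,[\Gamma:H_i]\to0 .$$

Willett and Yu [WY] showed that the large-girth constructions cannot embed such expanders. They asked whether an expander with geometric property (T) can embed coarsely in a group. Theorem B gives a weak embedding; I do not claim a coarse one. The algebra $A$ is noncommutative, and I make no claim about $A=\mathbb C$.

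**Method.** Gromov labels the edges of an expander independently at random and kills all cycles. Schreier graphs of a Kazhdan group have many short cycles, so independent labels would collapse the group. We take the labels from a linear code instead. They are rigid on the short cycles, yet independent along any two geodesics.

Sections 2 and 3 build $\Gamma$ and the representation that defines the code. Sections 4 and 5 build $G$ by graphical small cancellation, in the spirit of [Gro, Gru]. Section 6 uses the Kazhdan projection of $\Gamma$, following an idea of [HLS, WY]. The polynomial codes of [DLZ] were an inspiration.

Besides standard facts, we use Lafforgue's theorem [La1, §1.7] that $\mathrm{as}_r$ factors as
$$K_*^{\rm top}(G;A)\to K_*(\ell^1(G,A))\to K_*(A\rtimes_rG).\tag{1}$$

**Constants.** Put
$$\ell=2\cdot288^3,\qquad \ell'=2\ell+1,\qquad c=7\ell'.$$
Let $p>c$ be a sufficiently large prime and $q$ a sufficiently large power of $p$. Write $\Bbbk=\overline{\mathbb F}_p$. The letter $C$ denotes constants that depend only on the data fixed in Sections 2 and 3. The symbol $\mathbb E$ denotes an average over a finite set.

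## 2. A hyperbolic Kazhdan group

### Flags

A *flag* in a projective plane is an incident point and line, represented by column vectors $(a,b)$ with $b^Ta=0$. A *point pencil* is the set of flags with a given point, and a *line pencil* is the set of flags with a given line.

The incidence graph has the pencils as vertices and the flags as edges. Over any field it is bipartite of girth 6, and any two vertices of the same type have a common neighbour.

Let $E$ be the set of flags over $\mathbb F_q$. The letter $I$ denotes a pencil in $E$, and $I(\Bbbk)$ is the corresponding projective line of flags over $\Bbbk$.

Fix a linear form $\nu$ whose three coefficients are a basis of $\mathbb F_{q^3}$ over $\mathbb F_q$. Represent $e\in E$ by vectors $(a_e,b_e)$ with $\nu(a_e)=\nu(b_e)=1$. Let $x_e$ be evaluation at $(a_e,b_e)$ on forms of bidegree $(p,p)$ in $(a,b)$. For $S\subset E$, let $V_S$ be the $\mathbb F_p$-span of $\{x_e:e\in S\}$, and put $V=V_E$.

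Taking products of linear forms shows that forms of bidegree $(d,d')$ can take arbitrary values at any $\min(d,d')+1$ flags. In particular, any $p+1$ of the $x_e$ are linearly independent.

On a pencil $I$, one of $a,b$ is constant. Let $s$ be a nonconstant coordinate of the other normalized vector. Forms of bidegree $(p,p)$ restrict onto the polynomials in $s$ of degree at most $p$, and $x_e$ becomes evaluation at a point $s_e\in\mathbb F_{q^3}$.

**Lemma 2.1.** *A nonzero $\mathbb F_p$-linear functional on $V_I$ vanishes on at most $2|I|/p$ of the vectors $x_e$, $e\in I$.*

*Proof.* The functional is $x_e\mapsto\operatorname{Tr}_{\mathbb F_{q^3}/\mathbb F_p}f(s_e)$ for a polynomial $f$ of degree at most $p$. This equals $\operatorname{Tr}_{\mathbb F_q/\mathbb F_p}R(e)$, where $R$ is the sum of the three Galois conjugates of $f(s)$. The function $R$ is defined over $\mathbb F_q$, has degree at most $3p$, and has no rational pole.

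If the curve $y^p-y=R$ is not geometrically irreducible, then $R=h^p-h+\text{const}$ with $h$ defined over $\mathbb F_q$. The functional then has the same value on all $x_e$, and this value is nonzero.

Otherwise the curve has genus bounded in terms of $p$. Each zero of the functional gives $p$ rational points on it. The Hasse–Weil bound proves the claim for large $q$. ∎

### The group

Let $T=\bigoplus_{i\le c}V^{\otimes i}$ be the truncated tensor algebra over $\mathbb F_p$. In its unit group put
$$U_e=\exp(\mathbb F_px_e),\qquad F_S=\langle U_e:e\in S\rangle,\qquad P=F_E.$$
Since $p>c$, the Lazard correspondence gives $F_S=\exp\mathfrak L(V_S)$, where $\mathfrak L$ denotes the Lie subalgebra generated. In particular $F_S$ has class at most $c$ and abelianization $V_S$.

A word $u_1\cdots u_n$ with $u_j\in U_{e_j}\setminus\{1\}$ is *reduced* if $e_j\ne e_{j+1}$ for all $j$.

**Lemma 2.2.**

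(a) *For $g\in P$, we have $g\in F_S$ if and only if $g-1\in TV_S$.*

(b) *The prefixes $1,u_1,\dots,u_1\cdots u_n$ of a reduced word with $n\le c$ are linearly independent in $T$.*

*Proof.* (a) If $g-1$ lies in the left ideal $TV_S$, so does $\log g$. The Poincaré–Birkhoff–Witt theorem gives $\mathfrak L(V)\cap TV_S=\mathfrak L(V_S)$. The converse is clear.

(b) Extend the distinct vectors among the $x_{e_j}$ to a basis of $V$. The monomial $x_{e_1}\cdots x_{e_j}$ occurs in the $j$th prefix and in no earlier one. ∎

Let $\Gamma$ be the free product of the groups $F_I$, with the two copies of each $U_e$ identified. The natural map $\pi\colon\Gamma\to P$ is injective on every $F_I$. For $y\in P$ we abbreviate $y\pi(\gamma)$ to $y\gamma$.

Let $X$ be the bipartite graph whose vertices are the *chambers* $\gamma\in\Gamma$ and the *panels* $\gamma U_e$, with edges given by membership. A *cell* is the subgraph formed by the chambers of a coset $\gamma F_I$ and their panels with $e\in I$.

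By Lemma 2.2(b), cells have girth greater than $2c$. Let $\rho\ge c$ be their largest diameter. By the presentation of $\Gamma$, closed paths in cells normally generate $\pi_1(X)$.

**Lemma 2.3.** *The group $\Gamma$ is infinite and hyperbolic, and $\ker\pi$ is torsion-free.*

*Proof.* The complex with one triangle for each chain $\{\gamma\}\subset\gamma U_e\subset\gamma F_I$ is simply connected [BH, II.12]. Its three types of vertex links are the subdivided incidence graph, $K_{p,2}$, and a cell. Their girths are $12$, $4$, and at least $8$.

Make each triangle hyperbolic, with corresponding angles $\pi/6,\pi/2,\pi/4$. By the link condition [BH, II.5], the complex is CAT($-1$). It has no free faces, so it is unbounded. The action of $\Gamma$ is proper and cocompact. Every finite subgroup fixes a point, and so is conjugate into some $F_I$. ∎

Let $\mathsf p_e=\mathbb E_{u\in U_e}u\in\mathbb C\Gamma$ and $\Delta=\mathbb E_{e\in E}(1-\mathsf p_e)$. The next proof combines a tensor-square argument from [EJK] with a local-to-global estimate in the form used in [Oz].

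**Lemma 2.4.** *In $C^*_{\max}(\Gamma)$ we have $\Delta^2\ge\Delta/8$. Thus $\Gamma$ has property (T), and $C^*_{\max}(\Gamma)$ contains the Kazhdan projection onto the invariant vectors.*

*Proof.* Let $\beta_i$ be the largest value of $\|\mathbb E_{e\in I}\sigma(\mathsf p_e)\|$ over the nontrivial irreducible representations $\sigma$ of $F_I$ whose image has class at most $i$. Lemma 2.1 gives $\beta_1\le2/p$.

If such a $\sigma$ has dimension greater than one, its dimension is at least $p$, and the image of $\sigma\otimes\bar\sigma$ has class at most $i-1$. For a unit vector $v$, the invariant component of $v\otimes\bar v$ has squared norm $1/\dim\sigma$. Hence
$$\big(\mathbb E\|\mathsf p_ev\|^2\big)^2\le\mathbb E\|\mathsf p_ev\|^4\le\mathbb E\|\mathsf p_e(v\otimes\bar v)\|^2\le 1/p+\beta_{i-1}.$$
So $\beta_c\le1/4$ for large $p$. Therefore $\Delta_I=\mathbb E_{e\in I}(1-\mathsf p_e)$ satisfies $\Delta_I^2\ge\frac34\Delta_I$.

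Now let $v$ be a vector in a unitary representation of $\Gamma$, and put $h(e)=(1-\mathsf p_e)v$. This function on $E$ has mean $\Delta v$ and mean square $\|h\|^2=\langle\Delta v,v\rangle$.

Let $E_1,E_2$ average over the two types of pencils. The local estimate gives $\|E_jh\|^2\ge\frac34\|h\|^2$. On functions of mean zero, $E_1+E_2$ has norm $1+\sqrt q/(q+1)\le5/4$. Thus
$$\tfrac32\|h\|^2\le2\|\Delta v\|^2+\tfrac54\|h\|^2,$$
which is the claim. ∎

## 3. A linear cocycle

Put $\xi_1=a$, $\xi_2=b$, $\eta_1=b^T$, $\eta_2=a^T$, and
$$B_\alpha(e,e')=\eta_\alpha(e)\,\xi_\alpha(e').$$
Two flags lie in a common pencil if and only if $B_1(e,e')=B_2(e,e')=0$.

Identify the augmentation ideal $TV$ with $T^{<c}\otimes V$. A *parameter* $\phi$ consists of four $\mathbb F_p$-linear maps $\phi_{\alpha\beta}$, with $\alpha,\beta\in\{1,2\}$, from $T^{<c}$ to forms in $(a,b)$ over $\Bbbk$. Their bidegrees are chosen so that $\phi_{\alpha\beta}(w)\xi_\alpha\eta_\beta$ has bidegree $(p,p)$. Define $\theta^\phi\colon TV\to M_6(\Bbbk)$ in $3\times3$ blocks by
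$$\theta^\phi(w\otimes x)_{\alpha\beta}=x\big(\phi_{\alpha\beta}(w)\,\xi_\alpha\eta_\beta\big).$$
For a pair of parameters put
$$\theta=\begin{pmatrix}0&\theta^\phi\\ \theta^{\phi'}&0\end{pmatrix},\qquad \mathbf t=\operatorname{diag}(t_1I_3,t_2I_3,t_1I_3,t_2I_3),\qquad N(h)=1+\mathbf t\,\theta(h).$$

If $h,h'\in TV_I$, then $\theta(h)\mathbf t\theta(h')=0$, so $N(h)N(h')=N(h+h')$. It follows that
$$\kappa(y,g)=N(yg-y)\qquad(y\in P,\ g\in F_I)$$
defines homomorphisms $F_I\to GL_{12}(\Bbbk[t_1,t_2])\wr P$ which agree on the $U_e$. Hence $\kappa$ extends to $P\times\Gamma$, with
$$\kappa(y,\gamma\gamma')=\kappa(y,\gamma)\,\kappa(y\gamma,\gamma').$$

Below, *generic* means outside a proper Zariski closed set of parameters. The degree of a matrix is its total degree in $t_1,t_2$.

### Degrees

Fix a basis of $T^{<c}$. Write $h\in TV_I$ as $\sum_w w\otimes x_w$, with *components* $x_w\in V_I$. A flag $f\in I(\Bbbk)$ is *visible* in $h$ if there are a component $x$ and a binary form $\varphi$ of degree $p-2$ such that $x(\varphi\psi)=\psi(f)$ for all binary quadratic forms $\psi$ on the pencil.

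**Lemma 3.1.** *Let $e,e'\in I$.*

(a) *If $h=w\otimes x_e+w'\otimes x_{e'}$ with $e\ne e'$ and $w\neq0$, then $e$ is visible in $h$.*

(b) *If $h\in TV_I\setminus TV_{\{e,e'\}}$, where $e=e'$ is allowed, then some flag other than $e,e'$ is visible in $h$.*

*Proof.* For (a), take $\varphi$ vanishing at $e'$ but not at $e$.

For (b), choose a component $x\notin V_{\{e,e'\}}$. Let $\mathcal N$ be the space of quadratic forms all of whose degree $p$ multiples are killed by $x$. By duality, every common zero of $\mathcal N$ is visible.

Suppose $(s-s_e)(s-s_{e'})\in\mathcal N$. Then $x-x(1)x_e$ equals $\beta(x_{e'}-x_e)$ if $e\neq e'$, and $\beta\frac{d}{ds}\big|_{s_e}$ if $e=e'$, for some $\beta\in\Bbbk$. Since $x$ is an $\mathbb F_p$-combination of evaluations, we have $x(1)\in\mathbb F_p$ and
$$x\big((s-s_e)^p\big)=x(s-s_e)^p.$$
This forces $\beta\in\mathbb F_p$ in the first case and $\beta=0$ in the second, contrary to the choice of $x$. The same argument applies to the pairs $(e,e)$ and $(e',e')$. So every nonzero form in $\mathcal N$ has a zero outside $\{e,e'\}$, which settles the case $\dim\mathcal N\le1$.

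Two coprime quadratic forms generate all forms of degree $p$. So if $\dim\mathcal N\ge2$, then $\mathcal N$ consists of all forms vanishing at one flag $f$. It contains a form with a double zero at $f$, and hence $f\ne e,e'$. ∎

**Lemma 3.2.** *For generic $(\phi,\phi')$ the following holds. Let $f_i$ be visible in $h_i\in TV_{I_i}$ for $1\le i\le r$. If no two consecutive $f_i$ lie in a common pencil over $\Bbbk$, then $N(h_1)\cdots N(h_r)$ has degree $r$.*

*Proof.* Choose a coordinate $a^\circ$ of $a$ that is nonzero at $f_1$, and a coordinate $b^\circ$ of $b$ that is nonzero at $f_r$. One entry of $\mathbf t\theta(h_1)\cdots\mathbf t\theta(h_r)$ equals
$$\sum_\tau t_{\tau_0}\cdots t_{\tau_{r-1}}\Theta_\tau,$$
summed over the sequences $\tau_0,\dots,\tau_r\in\{1,2\}$ with $\tau_0=\tau_r=1$. Here
$$\Psi_\tau=a^\circ(e_1)\prod_{i=1}^{r-1}B_{\tau_i}(e_i,e_{i+1})\;b^\circ(e_r),$$
$$\Theta_\tau=\sum_{w_1,\dots,w_r}(x_{1,w_1}\otimes\cdots\otimes x_{r,w_r})\Big(\Psi_\tau\prod_i\phi^{(i)}_{\tau_{i-1}\tau_i}(w_i)(e_i)\Big).$$
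The variable $e_i$ ranges over the pencil $I_i$, the $x_{i,w}$ are the components of $h_i$, and $\phi^{(i)}$ alternates between $\phi$ and $\phi'$.

Call $\tau$ *admissible* if some tensor product of components is nonzero on some multiple of $\Psi_\tau$ of multidegree $(p,\dots,p)$. If $\tau$ is not admissible, then $\Theta_\tau=0$. Visibility provides an admissible sequence: take $\tau_i=1$ exactly when $B_1(f_i,f_{i+1})\neq0$.

We show that there is a coordinatewise least admissible $\tau$, and that $\Theta_\tau\ne0$ for it. Its term cannot then cancel, because every other admissible sequence contributes a higher power of $t_2$.

The forms $B_\alpha(e_i,e_{i+1})$ involve the following variables.

| Types of $I_i,I_{i+1}$ | $B_1$ | $B_2$ |
|---|---|---|
| point, point | $e_i$ | $e_{i+1}$ |
| line, line | $e_{i+1}$ | $e_i$ |
| point, line | both | neither |
| line, point | neither | both |

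Consider the last row. If $B_1=0$, the two pencils share a flag, and $B_2$ is a product of a linear form in $e_i$ and one in $e_{i+1}$. If $B_1\ne0$, changing $\tau_i$ from 2 to 1 replaces $\Psi_\tau$ by a divisor, and so preserves admissibility. Call $\tau$ *normal* if no such change is possible.

Divide $\{1,\dots,r\}$ into blocks. Each consecutive pair of type (point, line) is a block, and the other indices are singletons. For normal $\tau$, the form $\Psi_\tau$ is a product of constants and of one factor for each block. Admissibility can therefore be tested block by block.

For each block there is exactly one position $i\in\{0,\dots,r\}$ whose factor for $\tau_i=1$ involves the variables of that block. It is the middle position for a pair, the right position for a lone point pencil, and the left position for a lone line pencil. The other positions contribute to the block only when their value is 2.

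Let $\tau,\tau'$ be normal and admissible. The factor of a block for $\min(\tau,\tau')$ divides its factor for whichever of $\tau,\tau'$ agrees with the minimum at the distinguished position. All the constants are nonzero, since each occurs for $\tau$ or $\tau'$. So $\min(\tau,\tau')$ is normal and admissible. Hence a least admissible $\tau$ exists, and it is normal.

For this $\tau$, the number $\Theta_\tau$ is a nonzero constant times a product over the blocks of polynomials in $(\phi,\phi')$. Each of these polynomials is nonzero. Indeed, the restrictions of the forms $\phi_{\alpha\beta}(w)$ to a pencil are arbitrary, and the two members of a pair use different parameters. Only finitely many such polynomials occur, over all $r$ and all $h_i$. Generic parameters make them all nonzero. ∎

An *itinerary* is a product $g_1\cdots g_n$ in $\Gamma$ with $g_i\in F_{I_i}$, where $I_i$ and $I_{i+1}$ are adjacent in the incidence graph. Trivial factors are allowed. An itinerary is *minimal* if no shorter one has the same product.

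**Lemma 3.3.** *For generic parameters, every $y\in P$ and every minimal itinerary, the degrees $d_i=\deg\kappa(y,g_1\cdots g_i)$ satisfy*
$$d_j-d_i\ge(j-i)/C-C\qquad(i\le j).$$

*Proof.* Let $e_i$ be the flag common to $I_i$ and $I_{i+1}$. Put $y_i=yg_1\cdots g_i$ and $h_i=y_i-y_{i-1}$, so that $\kappa(y,g_1\cdots g_i)=N(h_1)\cdots N(h_i)$.

Call an index $1<i<n$ a *corner* if $g_i\in F_{\{e_{i-1},e_i\}}$. At a corner, minimality gives $e_{i-1}\ne e_i$. Thus $h_i=h_i^-+h_i^+$ uniquely, with $h_i^-\in Tx_{e_{i-1}}$ and $h_i^+\in Tx_{e_i}$. When $i$ and $i+1$ are both corners, put $z_i=h_i^++h_{i+1}^-\in Tx_{e_i}$.

*Claim: $z_i$ and $z_{i+1}$ cannot both vanish.*

If $z_i=0$, Lemma 2.2(a) gives $\pi(g_ig_{i+1})\in F_{\{e_{i-1},e_{i+1}\}}$. The vectors $x_{e_{i-1}},x_{e_i},x_{e_{i+1}}$ are independent. Apply the retractions that kill the third and the first of them. We obtain
$$g_i=uv,\qquad g_{i+1}=v^{-1}u',\qquad u\in U_{e_{i-1}},\ v\in U_{e_i},\ u'\in U_{e_{i+1}}.$$
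Such factorizations are unique. So if also $z_{i+1}=0$, then $g_ig_{i+1}g_{i+2}\in U_{e_{i-1}}U_{e_{i+2}}$ in $\Gamma$. Absorb these two letters into $g_{i-1}$ and $g_{i+3}$, and join $I_{i-1}$ to $I_{i+3}$ through a common neighbour. This shortens the itinerary and proves the claim.

Now regroup $N(h_2)\cdots N(h_{n-1})$ as follows. Split every corner into its two halves, and set aside $h_2^-$ and $h_{n-1}^+$ if they occur.

- Add each half that is adjacent to a non-corner $i$ to $h_i$. By Lemmas 2.2(a) and 3.1(b), the sum has a visible flag in $I_i(\Bbbk)\setminus\{e_{i-1},e_i\}$. Mark that flag.
- The remaining halves combine into the $z_i$. Delete those that vanish. In each maximal run of nonzero $z_i$ with consecutive indices, add the terms in pairs from the left. For each resulting term $z_i+z_{i+1}$, or final unpaired $z_i$, mark $e_i$. It is visible by Lemma 3.1(a).

At least one $e_i$ lies between two consecutive marked flags. At most three do. For if $e_i,\dots,e_{i+3}$ were unmarked and $i+1,i+2,i+3$ were corners, the pairing rule would force $z_{i+1}=z_{i+2}=0$.

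Two consecutive marked flags are therefore the end edges of a non-backtracking path with 3, 4 or 5 edges in the incidence graph over $\Bbbk$. This graph has girth 6, so the two flags share no pencil.

By Lemma 3.2, the product of the first $r$ regrouped factors has degree $r$. The marks occur with bounded gaps. Each $\kappa(y,g_1\cdots g_i)$ differs from the corresponding partial product by boundedly many factors $N(h)^{\pm1}$ at its two ends, each of degree at most one. The inequality follows. ∎

**Corollary 3.4.** *For generic parameters there is $M$ such that the following hold for all $y\in P$.*

(a) *Suppose chambers $\gamma_1,\dots,\gamma_r$ lie within distance $\rho$ of vertices that are pairwise at least $M$ apart on a geodesic of $X$. Then the matrices $\kappa(y,\gamma_i)$ are linearly independent over $\Bbbk$.*

(b) *If $g\in\ker\pi\setminus\{1\}$, then $\kappa(y,g)$ is not scalar.*

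*Proof.* (a) Order the chambers along the geodesic. Degree is Lipschitz on $\Gamma$, so by Lemma 3.3 the prefixes of a minimal itinerary for $\gamma_1^{-1}\gamma_r$ form a uniform quasi-geodesic. By the Morse lemma, each $\gamma_1^{-1}\gamma_i$ is within bounded distance of a prefix. For large $M$, the matrices $\kappa(y\gamma_1,\gamma_1^{-1}\gamma_i)$ thus have distinct degrees. Multiply them on the left by $\kappa(y,\gamma_1)$.

(b) The element $g$ has infinite order, so the matrices $\kappa(y,g)^n=\kappa(y,g^n)$ have unbounded degree. An invertible scalar matrix is constant. ∎

### Rigidity on cells

Take three pairs of parameters, with cocycles $\kappa_1,\kappa_2,\kappa_3$, and put
$$\boldsymbol\kappa=\kappa_1\otimes\kappa_2\otimes\kappa_3.$$
Tensor products are over the ground field, not over the polynomial ring.

Let $J_e\subset M_{12}(\Bbbk)$ consist of the matrices with columns in $(\Bbbk a_e\oplus\Bbbk b_e)^{2}$. For distinct $e,e'\in I$, the space $J_I=J_e+J_{e'}$ depends only on $I$. Set
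$$W=M_{12}(\Bbbk)^{\otimes3},\qquad W_I=\big(M_{12}(\Bbbk)+\mathbf tJ_I\big)^{\otimes3}.$$
Then $\dim W_I\le288^3$. For $g\in F_I$, left multiplication by $\boldsymbol\kappa(y,g)$ preserves $W_I$.

**Lemma 3.5.** *For generic parameters, every $y\in P$ and every reduced word $u_1\cdots u_\ell$ with all its flags in $I$ satisfy*
$$\sum_{j=0}^\ell\boldsymbol\kappa(y,u_1\cdots u_j)\,W=W_I.$$

*Proof.* These are finitely many Zariski open conditions. It suffices to satisfy each one separately.

By Lemma 2.2(b), the increments
$$h_j=yu_1\cdots u_j-yu_1\cdots u_{j-1}=w_j\otimes x_{e_j}$$
are linearly independent. By interpolation, the values $\phi_{\alpha\beta}(w_j)(e_j)$ can be prescribed independently, for every $j$ and each of the six parameters.

As these values vary, the spaces $\theta(h_j)M_{12}(\Bbbk)$ span $J_{e_j}$. So the spaces $N(h_{j+1})N(h_{j+2})M_{12}(\Bbbk)$ span $M_{12}(\Bbbk)+\mathbf tJ_I$, independently in each tensor factor.

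Thus, while the sum up to $j$ is a proper subspace of $W_I$, we can enlarge it by choosing the values for the next two steps. Since $\ell\ge2\dim W_I$, we reach $W_I$. ∎

Fix parameters for which Lemma 3.5 holds and Corollary 3.4 holds for each $\kappa_d$. All the data are defined over a finite field $k$. From now on $k$ is the ground field.

## 4. Finite graphs and their labels

Put $L_i=84\rho\cdot3^i$ for $i\ge1$. Specialize $(t_1,t_2)$ to a point over a finite extension $k_i$ of $k$, so that for $d=1,2,3$:

- Corollary 3.4(a) remains true, with independence over $k$, for geodesics of length at most $2L_i$;
- Corollary 3.4(b) remains true for $g$ at distance at most $L_i$ from $1$ in $X$.

After translation by $\gamma_1^{-1}$, these conditions require the non-vanishing of at most $e^{CL_i}$ nonzero polynomials, each of degree at most $CL_i$. Their product has a non-root over any field larger than its degree. So we may take $|k_i|\le e^{CL_i}$.

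Write $\bar{\boldsymbol\kappa}$ for the specialized cocycle, with values in $M_{12}(k_i)^{\otimes_k3}$. Define
$$H_i=\{g\in\ker\pi:\bar{\boldsymbol\kappa}(1,g)=1\},\qquad Z_i=H_i\backslash X,\qquad Y_i=H_i\backslash\Gamma.$$

A chamber $z=H_i\gamma$ is determined by $\pi(z)=\pi(\gamma)$ and $\bar{\boldsymbol\kappa}(z)=\bar{\boldsymbol\kappa}(1,\gamma)$. Hence $|Y_i|\le e^{CL_i}$. The map $X\to Z_i$ is a covering and is injective on cells.

Call a closed path in $Z_i$ *essential* if it does not lift to a closed path in $X$. By the second condition above, essential paths have length at least $L_i$. In particular $\bigcap_i H_i=1$, so $\Gamma$ is residually finite.

We shall choose an integer $m$ and $k$-linear maps $\omega_i\colon M_{12}(k_i)^{\otimes_k3}\to k^m$. The *label* of a chamber $z\in Y_i$ is
$$\Big(\pi(z),\ w\mapsto\omega_i(\bar{\boldsymbol\kappa}(z)w)\Big)\in P\times\operatorname{Hom}(W,k^m).$$
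Orient the edge from $z$ to its panel $zU_e$, and label it by $e$ together with the label of $z$.

All edge labels lie in one finite alphabet $\Sigma$, independent of $i$. Distinct edges at a vertex have distinct labels. So do distinct edges of a cell.

**Lemma 4.1.** *Suppose that a non-backtracking path of length at least $\ell'$ in a cell of $Z_i$ has the same label as a path in $Z_j$. Then there is a label-preserving isomorphism from that cell onto a cell of $Z_j$ that carries the first path to the second.*

*Proof.* The paths pass through chambers $zu_1\cdots u_n$ and $z'u_1\cdots u_n$, for $0\le n\le\ell$, where $\pi(z)=\pi(z')$ and the word is reduced. By Lemma 3.5, the maps
$$w\mapsto\omega_i(\bar{\boldsymbol\kappa}(z)\bar w),\qquad w\mapsto\omega_j(\bar{\boldsymbol\kappa}(z')\bar w)$$
agree on all of $W_I$. Here bars denote the respective specializations. Hence $zg$ and $z'g$ have the same label for every $g\in F_I$. ∎

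A *segment* is a path in some $Z_i$ that has length between $L_i$ and $2L_i$ and lifts to a geodesic of $X$. A *configuration* consists of the following data.

- Finitely many disjoint intervals in the sphere, each identified with a segment.
- Disjoint curves, called *chords*, that meet the intervals only at their ends. Each chord joins two edges, and no edge is used twice.
- For each chord, two **distinct** chambers of $\bigsqcup_i Z_i$ **with the same label**, one for each end. Each lies within distance $\rho$ of the chamber of the edge at that end.

**Proposition 4.2.** *For large $m$, the maps $\omega_i$ can be chosen so that every configuration of total length $\Lambda>0$ has fewer than $\Lambda/(252\rho)$ chords.*

*Proof.* Put $\delta=1/(2520\rho)$. Given $\omega_1,\dots,\omega_{i-1}$, choose $\omega_i$ uniformly at random. We first show that with positive probability there is no configuration of either of the following kinds.

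(I) Two segments of $Z_i$, possibly the same interval, joined by at least $\delta L_i$ chords.

(II) A segment $\sigma$ of $Z_i$, together with segments of $Z_1,\dots,Z_{i-1}$ of total length at most $2L_i/\delta$. Each of the latter is joined to $\sigma$, and there are at least $\delta L_i$ such chords.

*Counting candidates.* Ignore the condition on labels. A candidate is a connected planar map with at most $CL_i$ edges, and there are at most $e^{CL_i}$ such maps [Tu]. There are at most $e^{Cn}$ segments of length $n$, and boundedly many choices of chambers for each chord. So there are at most $e^{CL_i}$ candidates, with $C$ independent of $m$ and $i$.

*Candidates of kind (II).* Keep at least $L_i/C$ chords whose ends on $\sigma$ are pairwise more than $M+1$ apart. The corresponding tensors $\bar{\boldsymbol\kappa}(z)$ are linearly independent, and $\omega_i$ must take prescribed values on them. The probability of this is at most $|k|^{-mL_i/C}$.

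*Candidates of kind (I).* Keep $r\ge L_i/C$ chords whose first ends are pairwise more than $M+1$ apart, and whose second ends are too. Let $z_n\ne z_n'$ be their chambers, and put $A_n=\bar{\boldsymbol\kappa}(z_n)$ and $A'_n=\bar{\boldsymbol\kappa}(z'_n)$. The labels can agree only if $\pi(z_n)=\pi(z_n')$, and then $A_n\ne A_n'$.

Within each of the two families, the tensor factors in each of the three slots are linearly independent. Discard every $A'_j$ that is proportional to some $A_n$. We claim that the remaining tensors of both families are independent. This is an easy case of the uniqueness of tensor decompositions [Kr].

Suppose $\sum\lambda_nA_n=\sum\lambda_j'A_j'$ with some $\lambda_n\neq0$. Contract the first slot with a functional that isolates $A_n$. The result has rank one, so the second and third factors of $A_n$ are proportional to those of one remaining $A_j'$. Contracting the third slot instead matches the first two factors of $A_n$ with those of some $A'_{j'}$. The second slot shows that $j=j'$. So $A_j'$ is proportional to $A_n$, a contradiction.

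In the resulting basis, each $A_n-A_n'$ is nonzero and involves at most two basis vectors. Each basis vector occurs in at most two of these differences. So at least $r/3$ of the differences are independent. The probability that $\omega_i$ kills them all is at most $|k|^{-mL_i/C}$.

For $m$ large, independently of $i$, the union bound now gives a suitable $\omega_i$.

*General configurations.* Suppose a configuration has at least $10\delta\Lambda$ chords. Call two different intervals $\sigma,\sigma'$ a *light pair* if fewer than $\delta\min(|\sigma|,|\sigma'|)$ chords join them.

The adjacency graph of the intervals is planar, so it can be oriented with out-degree at most 5. Light pairs therefore carry at most $5\delta\Lambda$ chords. Assign every other chord to the longer of its two intervals. Some interval $\sigma$, a segment of some $Z_i$, receives at least $5\delta|\sigma|$ chords.

Since (I) is excluded, none of these chords goes to another segment of $Z_i$, and fewer than $\delta L_i$ of them return to $\sigma$. The rest go to segments $\sigma'$ of earlier graphs, each joined to $\sigma$ by at least $\delta|\sigma'|$ chords. These segments have total length at most $|\sigma|/\delta$. This is a configuration of kind (II), a contradiction. ∎

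Fix such $m$ and $\omega_i$.

## 5. The group $G$

Let $G_0$ be the group generated by $\Sigma$ whose relators are the labels of all closed paths in cells of all the $Z_i$. Let $G_j$ be its quotient by the labels of all closed paths in $Z_1,\dots,Z_j$. Put $G=\varinjlim G_j$.

Inessential closed paths have trivial label in $G_0$. So reading labels defines homomorphisms $H_i\to G_0$.

**Proposition 5.1.** *For every $j\ge0$, the homomorphism $H_{j+1}\to G_j$ is injective.*

*Proof.* Suppose not. Then the label of some essential closed path $w_0$ in $Z_{j+1}$ equals, in $G_0$, a product of conjugates of labels of closed paths $w_1,\dots,w_n$ in $Z_1,\dots,Z_j$.

Choose such data with $n$ minimal, so that all the paths are essential. Replace each path by a shortest one representing the same conjugacy class in its group $H_i$. Every subpath of these cyclic paths then lifts to a geodesic.

Write the resulting identity in the free group using as few cell relators as possible. Van Kampen's lemma [LS, V.1] gives a connected labelled graph in the sphere. It has $n+1$ *large* faces, corresponding to $w_0,\dots,w_n$. Its other faces are *small*, and correspond to closed paths in cells.

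All face labels are cyclically reduced, so no vertex has degree one. Erase the vertices of degree two and call the resulting edges *arcs*. If the graph is a circle, keep one vertex.

**Step 1. An arc with small faces on both sides has length less than $\ell'$.**

If the two faces are different and the arc has length at least $\ell'$, Lemma 4.1 merges them into one small face. This contradicts minimality.

If a small face lies on both sides of an edge $\varepsilon$, its boundary has the form $\varepsilon\beta\varepsilon^{-1}\beta'$. Edges of a cell have distinct labels, so $\beta$ and $\beta'$ are closed in the cell. Delete $\varepsilon$ together with the part of the diagram on the side away from $w_0$. This removes at least one face, again contradicting minimality.

**Step 2. Contacts.**

A *contact* is an arc of length at least $\ell'$ between a small face and a large face. By Lemma 4.1, it determines an embedding of the cell of the small face into the graph $Z_i$ of the large face.

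Since a contact lifts to a geodesic, it is a geodesic in the cell. Its length is therefore at most $\rho$, and at most half the perimeter of the small face. That perimeter exceeds $2c=14\ell'$.

Thus every arc of a small face has length at most $\rho$. Moreover, a small face with at most one contact has at least 7 arcs.

**Step 3. Chords.**

Consider curves of two types between large faces: a short curve across an edge with large faces on both sides, and a curve across a small face joining two of its contacts. Call these curves *chords*.

A chord determines two chambers with the same label. For the first type, take the chambers of the two readings of the edge. For the second type, take the images of one chamber of the cell under the two embeddings. We show that these two chambers are distinct.

A chord from a large face to itself closes up, through that face, to a simple closed curve. We claim that each side of this curve contains another large face.

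If not, choose a counterexample whose side $D$ without large faces contains the fewest faces. Every small face in $D$ has at most one contact, since two contacts would give a smaller counterexample. Let $\mathsf v\ge1$, $\mathsf e$ and $\mathsf f$ count the vertices, arcs and faces lying wholly in $D$. At most two arcs cross the curve, so
$$\mathsf v-\mathsf e+\mathsf f\ge1,\qquad 3\mathsf v\le2\mathsf e+2,\qquad7\mathsf f\le2\mathsf e .$$
These inequalities give $1\le\frac23-\frac{\mathsf e}{21}$, which is impossible. This proves the claim.

Now suppose that the two chambers of a chord coincide, in $Z_i$ say. For a chord of the second type, the two embeddings of the cell then coincide. So, for either type, the diagram contains a possibly empty path $\zeta$ parallel to the chord whose label can be read in $Z_i$ between the corresponding points of the two boundaries.

If the two large faces are different, neither is $w_0$, because $w_0$ is the only one from $Z_{j+1}$. Joining them along $\zeta$ replaces them by one closed path in $Z_i$. This lowers $n$.

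If they are the same face, $\zeta$ splits its boundary into two closed paths in $Z_i$ and splits the diagram into two. Keep the side containing $w_0$. If the split face is $w_0$ itself, keep a side whose new closed path is essential. By the claim, this lowers $n$.

Both cases contradict minimality, so the two chambers are distinct.

**Step 4. There are many chords.**

Let $\Lambda$ be the total perimeter of the large faces, and let $a$ be the number of edges with large faces on both sides. Let $b$ be the number of contacts on small faces that have at least two contacts. Let $s$ be the number of the other small faces.

By Euler's formula and Step 2,
$$7s\le2\,\#\{\text{arcs}\}\le6(n+1+b+s).$$
Hence $s\le6(n+1+b)$, and there are at most $42(n+1+b)$ arcs. Therefore
$$\Lambda\le2a+42\rho\,(n+1+b).$$
Every large face has perimeter at least $84\rho$, so $42\rho(n+1)\le\Lambda/2$. It follows that
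$$a+b/3\ge\Lambda/(252\rho).$$

Take all $a$ chords of the first type. In each small face, join consecutive contacts in disjoint pairs. This gives at least $a+b/3$ disjoint chords. Cut the boundaries of the large faces into segments, and push these slightly into the faces. By Step 3 the result is a configuration, and it violates Proposition 4.2. ∎

## 6. Proof of Theorem A

### The algebra and the projection

For $z\in Y_i$ and $\gamma\in\Gamma$, choose a lift $\tilde z\in\Gamma$ and a path in $X$ from $\tilde z$ to $\tilde z\gamma$. Let $\alpha(z,\gamma)\in G_0$ be the label of its image in $Z_i$. This is well defined, and
$$\alpha(z,\gamma\gamma')=\alpha(z,\gamma)\,\alpha(z\gamma,\gamma').$$
For fixed $\gamma$, it takes finitely many values on $\bigsqcup_i Y_i$.

All closed paths have trivial label in $G$. So there are maps $f_i\colon Y_i\to G$ with
$$\alpha(z,\gamma)=f_i(z)^{-1}f_i(z\gamma)\quad\text{in }G.\tag{2}$$

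Let $\mathcal C_i=C(Y_i)\rtimes_{\max}\Gamma$. It is densely spanned by partial isometries $[z,\gamma]$ satisfying
$$[z,\gamma][z',\gamma']=\delta_{z\gamma,z'}[z,\gamma\gamma'].$$
A choice of coset representatives $\gamma_z$ gives an isomorphism
$$\mathcal C_i\cong M_{Y_i}(C^*_{\max}H_i),\qquad[z,\gamma]\mapsto e_{z,z\gamma}\otimes\gamma_z\gamma\gamma_{z\gamma}^{-1}.\tag{3}$$

Give $[z,\gamma]$ the degree $\alpha(z,\gamma)$. Let $\mathcal B\subset\prod_i\mathcal C_i$ be the $*$-algebra generated by the elements
$$v_{\gamma,g}=\Big(\sum_{z\in Y_i,\ \alpha(z,\gamma)=g}[z,\gamma]\Big)_{i}\qquad(\gamma\in\Gamma,\ g\in G_0).$$
It is graded by $G_0$ and has countable dimension. The finite sums $v_\gamma=\sum_gv_{\gamma,g}$ form a unitary representation of $\Gamma$ in $\mathcal B$.

Let $\mathcal D$ be the algebra of finitely supported $G\times G$ matrices over $\mathcal B$, with the norm of $\mathcal K(\ell^2G)\otimes\prod_i\mathcal C_i$. Choose a lift $\tilde x\in G_0$ of each $x\in G$. Grade $\mathcal D$ by $G_0$ by setting
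$$\deg(e_{x,y}\otimes b)=\tilde x\,\deg(b)\,\tilde y^{-1}.$$
This induces gradings by every $G_j$ and by $G$.

Let $A_0$ be the part of $\mathcal D$ of degree $1\in G$, and **let $A$ be its closure**. The group $G$ acts on $A$ by $\operatorname{Ad}\lambda_g$, where $\lambda$ is the left regular representation.

The part of $\mathcal D$ of degree $g\in G$ is $A_0\lambda_g$. So $\mathcal D$ is the algebraic crossed product of $A_0$ by $G$. The representation $\gamma\mapsto e_{1,1}\otimes v_\gamma$ therefore gives a homomorphism
$$C^*_{\max}\Gamma\to A\rtimes_{\max}G.$$
**Let $\mathbf p$ be the image of the Kazhdan projection.**

**Lemma 6.1.** *The coordinate map $r_i\colon\mathcal D\to\mathcal K(\ell^2G)\otimes\mathcal C_i$ extends to $A\rtimes_rG$.*

*Proof.* The projections
$$Q_g=\sum_{z\in Y_i}e_{gf_i(z),\,gf_i(z)}\otimes[z,1]\qquad(g\in G)$$
are orthogonal and sum strictly to 1. They satisfy $\lambda_hQ_g\lambda_h^{-1}=Q_{hg}$, and by (2) they commute with $r_i(A)$. So the covariant pair $(r_i|_A,\lambda)$ is the regular representation induced from $Q_1r_i|_A$. ∎

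### An obstruction in $\ell^1$

**Lemma 6.2.** *Let $H$ be an infinite, torsion-free, residually finite group. There is no $t\in\ell^1(H)$ such that*
$$\sum_{h\in H}t(h)\operatorname{tr}\sigma(h)=\dim\sigma^H$$
*for every finite-dimensional unitary representation $\sigma$ of $H$.*

*Proof.* Suppose $t$ exists. Characters span the class functions. So for every finite quotient $Q$ of $H$ and every conjugation-invariant set $S\subset Q$,
$$\sum_{h\mapsto S}t(h)=|S|/|Q|.$$
Choose a finite set $F\subset H$ with $\sum_{h\notin F}|t(h)|<1/2$. Choose $Q$ so that $|Q|$ and the orders in $Q$ of all elements of $F\setminus\{1\}$ exceed $2|F|$.

Every element of $F$ then has a centralizer of order greater than $2|F|$ in $Q$. So the complement $S$ of their conjugacy classes has $|S|/|Q|>1/2$. This contradicts the displayed identity. ∎

### Conclusion

Suppose that $[\mathbf p]\in K_0(A\rtimes_rG)$ lies in the range of $\mathrm{as}_r$. By (1), it comes from $K_0(\ell^1(G,A))$.

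Exhaust $G$ by an increasing sequence of finite sets $S_j$. Let $\mathcal D_j$ be the completion of $M_{S_j}(\mathcal B)\subset\mathcal D$ in the norm
$$\|d\|_j=\sum_{g\in G_j}\|d_g\|,$$
where the $d_g$ are the homogeneous components of $d$ for the $G_j$-grading. These are Banach algebras, with contractive homomorphisms $\mathcal D_j\to\mathcal D_{j+1}$.

A given $d\in\mathcal D$ involves only finitely many degrees in $G_0$. So $\|d\|_j=\|d\|_{\ell^1(G,A)}$ for large $j$. Hence $\ell^1(G,A)=\varinjlim\mathcal D_j$. By continuity of $K$-theory, $[\mathbf p]$ comes from a class $[\mathbf e]-[\mathbf e']\in K_0(\mathcal D_j)$ for some $j$.

Put $H=H_{j+1}$. Using (3), regard $r_{j+1}$ as a map
$$\mathcal D_j\to M_{S_j\times Y_{j+1}}(C^*_{\max}H).$$
By Proposition 5.1, distinct elements of $H$ in a fixed matrix position have distinct degrees in $G_j$. So each entry of $r_{j+1}(d_g)$ is a multiple of a single element of $H$. Its $\ell^1$-norm equals its $C^*$-norm, which is at most $\|d_g\|$. Therefore $r_{j+1}$ maps $\mathcal D_j$ into matrices over $\ell^1(H)$.

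Let $t\in\ell^1(H)$ be the difference of the matrix traces of the idempotents $r_{j+1}(\mathbf e)$ and $r_{j+1}(\mathbf e')$.

Let $\sigma$ be a finite-dimensional unitary representation of $H$. By Lemma 6.1, the composition $\sigma\circ r_{j+1}$ induces a homomorphism
$$K_0(A\rtimes_rG)\to K_0(\mathcal K)=\mathbb Z.$$
We compute its value on $[\mathbf p]$ in two ways. From $\mathbf e$ and $\mathbf e'$, the value is $\sum_ht(h)\operatorname{tr}\sigma(h)$. From the definition of $\mathbf p$, it is the dimension of the space of $\Gamma$-invariant vectors in $\operatorname{Ind}_H^\Gamma\sigma$, which is $\dim\sigma^H$.

The group $H$ has finite index in $\ker\pi$, so it is infinite, torsion-free and residually finite. This contradicts Lemma 6.2. Hence $[\mathbf p]$ is not in the range of $\mathrm{as}_r$.

Finally, $\mathbf p$ defines a class in $K_0(A\rtimes_\mu G)$ for every intermediate completion. If that class were in the range of $\mathrm{as}_\mu$, its image in $K_0(A\rtimes_rG)$ would be in the range of $\mathrm{as}_r$. This proves Theorem A. ∎

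## 7. Proof of Theorem B

Lemmas 2.3 and 2.4 show that $\Gamma$ is an infinite hyperbolic Kazhdan group. By Corollary 3.4(b), it embeds in
$$GL_{12}(k[t_1,t_2])\wr P\subset GL_{12|P|}(k[t_1,t_2]).$$
The maps $f_i$ of (2) are uniformly Lipschitz.

Suppose that for infinitely many $i$ some fibre of $f_i$ has density bounded below. After translating $f_i$, assume that it is the fibre over $1$. The graphs $Y_i$ are expanders, by Lemma 2.4. So for each $\varepsilon>0$ there is $R$ such that the $R$-neighbourhood $S$ of this fibre has density at least $1-\varepsilon$.

The set $f_i(S)$ lies in a fixed ball of $G$. For large $i$, the group $G_{i-1}$ agrees with $G$ on any prescribed ball. So $f_i|_S$ lifts to $G_{i-1}$ and satisfies (2) there along all edges within $S$. By Proposition 5.1, every closed path in $S$ is inessential.

Hence $S$ lifts to a finite subset of $\Gamma$ whose boundary has size at most $C\varepsilon|S|$. Since $\varepsilon$ is arbitrary, $\Gamma$ is amenable. This is impossible for an infinite Kazhdan group. ∎

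## References

[AF] V. Alekseev, M. Finn-Sell, *Controlled analytic properties and the Baum–Connes conjecture*, arXiv:2611.36244.

[BEW1] A. Buss, S. Echterhoff, R. Willett, *Exotic crossed products and the Baum–Connes conjecture*, J. reine angew. Math. 740 (2018).

[BEW2] A. Buss, S. Echterhoff, R. Willett, *The minimal exact crossed product*, Doc. Math. 23 (2018); erratum in arXiv:1804.02725.

[BGW] P. Baum, E. Guentner, R. Willett, *Expanders, exact crossed products, and the Baum–Connes conjecture*, Ann. K-Theory 1 (2016).

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[DLZ] I. Dinur, S. Liu, R. Y. Zhang, *New codes on high dimensional expanders*, preprint, 2023.

[EJK] M. Ershov, A. Jaikin-Zapirain, M. Kassabov, *Property (T) for groups graded by root systems*, Mem. Amer. Math. Soc. 249 (2017).

[Gro] M. Gromov, *Random walk in random groups*, Geom. Funct. Anal. 13 (2003).

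[Gru] D. Gruber, *Groups with graphical C(6) and C(7) small cancellation presentations*, Trans. Amer. Math. Soc. 367 (2015).

[HK] N. Higson, G. Kasparov, *E-theory and KK-theory for groups which act properly and isometrically on Hilbert space*, Invent. Math. 144 (2001).

[HLS] N. Higson, V. Lafforgue, G. Skandalis, *Counterexamples to the Baum–Connes conjecture*, Geom. Funct. Anal. 12 (2002).

[KLQ] S. Kaliszewski, M. B. Landstad, J. Quigg, *Coaction functors, II*, arXiv:1701.02007.

[Kr] J. B. Kruskal, *Three-way arrays: rank and uniqueness of trilinear decompositions*, Linear Algebra Appl. 18 (1977).

[La1] V. Lafforgue, *K-théorie bivariante pour les algèbres de Banach et conjecture de Baum–Connes*, Invent. Math. 149 (2002).

[La2] V. Lafforgue, *La conjecture de Baum–Connes à coefficients pour les groupes hyperboliques*, J. Noncommut. Geom. 6 (2012).

[LS] R. Lyndon, P. Schupp, *Combinatorial Group Theory*, Springer, 1977.

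[OAI] OpenAI, *An irrational-trace counterexample to reduced Baum–Connes*, preprint, September 2026.

[Os] D. Osajda, *Small cancellation labellings of some infinite graphs and applications*, Acta Math. 225 (2020).

[Oz] N. Ozawa, *Noncommutative real algebraic geometry of Kazhdan's property (T)*, J. Inst. Math. Jussieu 15 (2016).

[Tu] W. T. Tutte, *A census of planar maps*, Canad. J. Math. 15 (1963).

[WY] R. Willett, G. Yu, *Higher index theory for certain expanders and Gromov monster groups II*, Adv. Math. 229 (2012).
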